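\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eproof}{\hfill$\square$\medskip}

\begin{document}

\title{Exponential spectra of Bernoulli convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bernoulli convolution $\mu_b$ with contraction ratio $1/b$ has an exponential orthonormal basis only when $b$ is an even integer. We show that for a class of irrational Pisot numbers, such as $b=3+\sqrt5$, it has exponential Riesz bases with bounds arbitrarily close to $1$. Thus a singular self-similar measure can have an exponential Riesz basis without being spectral. We also prove that $\mu_b$ has a Fourier frame for every $b>2$ outside two explicit classes of algebraic integers. Both classes contain true exceptions: to the known odd integers we add the quadratic units.
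\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a compactly supported Borel probability measure on $\R$, and write $e_\lambda(x)=e^{2\pi i\lambda x}$. For a countable set $\Lambda\subset\R$, the system $E(\Lambda)=\{e_\lambda:\lambda\in\Lambda\}$ is a {\it Fourier frame} of $L^2(\mu)$, with bounds $A,B>0$, when
$$
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle|^2\le B\|f\|^2,\qquad f\in L^2(\mu).
$$
A Fourier frame that is also a basis is an {\it exponential Riesz basis}. In the terminology of He, Lai and Lau [HLL], $\mu$ is {\it spectral}, {\it R-spectral} or {\it F-spectral} according as some $E(\Lambda)$ is an orthonormal basis, a Riesz basis or a frame of $L^2(\mu)$.

\medskip

The main theorem of [HLL] concerns convolutions $\eta*\nu$, where $\eta$ is finitely supported on the integers and $\nu$ is a measure on $[0,1]$ having a Riesz basis with integer frequencies. Such a convolution is R-spectral, and giving $\eta$ unequal weights produced the first singularly continuous R-spectral measure that is not spectral. That measure is assembled from finitely many copies of a spectral one. Lai and Wang [LW] later found Moran measures that have Fourier frames but only finitely many mutually orthogonal exponentials. Neither construction answers the following question, which goes back to Dutkay, Han and Weber [DHW1] and is recorded in [HLL]:

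\medskip

{\it Can a singular self-similar measure be R-spectral, or at least F-spectral, without being spectral?}

\medskip

The basic test case is the {\it Bernoulli convolution} $\mu_b$, $b>1$. It is the distribution of $\sum_{k\ge1}x_kb^{-k}$, where the digits $x_k$ are independent and uniform on $\{0,1\}$. For $b>2$ it is a singularly continuous measure on a Cantor set. Jorgensen and Pedersen [JP] showed that $\mu_b$ is spectral if $b$ is an even integer, and Dai [D] proved the converse.

For the other values of $b$, all the results on frames that we know of are negative. De Dios Pont, Liehr and Taylor [PLT] showed that $\mu_b$ is not F-spectral when $b$ is an odd integer, settling a problem of Strichartz [St]. Independently, Fu, Song and Wang [FSW] obtained this for every $b>2$ having a power that is an odd integer; see also [FW]. Wang and Tang [WT] showed that $\mu_b$ is not F-spectral for $1<b<2$; see also [W].

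\medskip

Our first theorem answers the question in its stronger form. By the {\it norm} of an algebraic integer we mean the absolute value of the constant term of its minimal polynomial; the {\it units} are those of norm $1$. A {\it Pisot number} is a real algebraic integer $b>1$ whose other conjugates have modulus less than $1$.

\begin{theo}\label{th1.1}
Let $b$ be an irrational Pisot number with even norm $a$, and suppose that its other conjugates have modulus less than $\cos^2(\pi/2a)$. Then for every $\varepsilon\in(0,1)$, the space $L^2(\mu_b)$ has an exponential Riesz basis with bounds $1-\varepsilon$ and $1+\varepsilon$. In particular $\mu_b$ is R-spectral, although it is not spectral.
\end{theo}

Here $b>a\ge2$, so these measures are singular.

\begin{example}\label{ex1.2}
{\it Theorem \ref{th1.1} applies to every quadratic Pisot number $b>4$ of even norm, for instance $2+\sqrt6$ and $3+\sqrt5$. It also applies to all sufficiently high powers of any irrational Pisot number of even norm.}
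\end{example}

For frames we can decide all but countably many parameters. Let ${\mathcal E}$ be the union of the following two classes:

\smallskip
\ (i) the algebraic units;

(ii) the algebraic integers of odd norm all of whose conjugates have modulus greater than $1$.

\begin{theo}\label{th1.3}
If $b>2$ and $b\notin{\mathcal E}$, then $\mu_b$ is F-spectral.
\end{theo}

Thus $\mu_{5/2}$, $\mu_{7/3}$ and $\mu_\pi$ have Fourier frames, whereas $\mu_3$ has none. Since $\mu_2$ is Lebesgue measure on $[0,1]$, the results of [PLT] and [WT] quoted above give the following classification.

\begin{coro}
For $b>1$ with $b\notin{\mathcal E}$, the measure $\mu_b$ is F-spectral if and only if $b\ge2$. For rational $b>1$, it is F-spectral if and only if $b\ge2$ and $b$ is not an odd integer.
\end{coro}

Class (ii) contains the odd integers, so it cannot be dropped from Theorem \ref{th1.3}. Our last theorem shows that class (i) cannot be dropped either.

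\begin{theo}\label{th1.5}
Let $b>2$, and suppose that $b^m+b^{-m}$ is an even integer for some integer $m\ge1$. Then $\mu_b$ is not F-spectral. This applies to every quadratic unit $b>2$.
\end{theo}

We do not obtain a complete classification inside ${\mathcal E}$, nor a converse to Theorem \ref{th1.1}.

\medskip

Several ideas in the proofs come from earlier work. For Theorem \ref{th1.1} we label a binary tree with frequencies, as in [DHS] and [DHL], test completeness by a measure on paths, as in [DJ], and perturb an orthogonal structure by summable errors, as in [LW]. The new point is that for a Pisot number the errors can be made summable while the paths still terminate. For Theorem \ref{th1.3} we first construct a frame measure in the sense of [DHW2], and then sample it by the theorem of Freeman and Speegle [FS]. The use of convex combinations in Section 4 is borrowed from the theory of quasicentral approximate units [A]. Theorem \ref{th1.5} builds on the dominated convergence argument of [PLT] and [FSW], with a different test function.

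\medskip

The paper is organized as follows. Section 2 fixes the notation. Theorem \ref{th1.1} and Example \ref{ex1.2} are proved in Section 3. In Section 4 we give a criterion for the existence of Fourier frames, and in Section 5 we use it to prove Theorem \ref{th1.3}. Theorem \ref{th1.5} is proved in Section 6.

\section{Digits and characters}

From now on $b>2$, $\mu=\mu_b$ and $K=\operatorname{supp}\mu$. Put $h=1/(b-1)$ and $\Delta=1-h>0$. Then $K\subset[0,h]$, and
\begin{equation}\label{eq2.1}
|x-y|\ge\Delta b^{-k}\quad\hbox{if the digits of $x,y\in K$ first differ at place $k$}.
\end{equation}
So the digits $x_k$ are well-defined functions on $K$. We will use the formula
$$
|\widehat\mu(\xi)|=\prod_{k\ge1}|\cos(\pi\xi/b^k)|.
$$

Write $x=x^{(n)}+b^{-n}\tau^nx$, where $x^{(n)}=\sum_{k\le n}x_kb^{-k}$ and $\tau$ shifts the digits. Let $D_n$ be the set of the $2^n$ points $x^{(n)}$. A {\it cylinder of level $n$} is a subset of $K$ obtained by fixing $x^{(n)}$. Let $V_n\subset L^2(\mu)$ be the space of functions of $x^{(n)}$, and let $E_n$ be the orthogonal projection onto it. Then $E_n\to I$ strongly, and $L^2(\mu)=V_n\otimes L^2(\mu)$, the second factor consisting of the functions of $\tau^nx$. Let $\Pi_k$ be the orthogonal projection onto the functions that change sign when the digit $x_k$ is flipped. The $\Pi_k$ commute, and $E_n=\prod_{k>n}(I-\Pi_k)$.

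For a real sequence $\alpha=(\alpha_k)$, let $N_n(\alpha)$ be the orthogonal projection onto
$$
\Big\{\exp\Big(2\pi i\sum_{k\le n}\alpha_kx_k\Big)f(\tau^nx):\ f\in L^2(\mu)\Big\}.
$$

\begin{lem}\label{th2.1}
{\rm (i)} If $\alpha'_k=\alpha_k$ for $k<n$ and $\alpha_n'=\alpha_n+\frac12$, then $N_{n-1}(\alpha)=N_n(\alpha)+N_n(\alpha')$.

{\rm (ii)} If $f\in V_{n-1}$, then $\|N_n(\alpha)f\|^2=\cos^2(\pi\alpha_n)\|N_{n-1}(\alpha)f\|^2$.

{\rm (iii)} If $\sum|\alpha_k|<\infty$, then $N_n(\alpha)$ decreases to the projection onto the function $v(x)=\exp(2\pi i\sum_k\alpha_kx_k)$.
\end{lem}

\noindent{\bf Proof.} The functions $e^{2\pi i\alpha_nx_n}$ and $e^{2\pi i\alpha'_nx_n}$ form an orthonormal basis for the functions of $x_n$, and the first has mean of modulus $|\cos\pi\alpha_n|$. This gives (i) and (ii). In (iii), the range of $N_n(\alpha)$ consists of the products of $v$ with functions of $\tau^nx$, and the zero-one law applies. \eproof

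Suppose now that $b$ is an algebraic integer of norm $a$. Put $R=\Z[b]$ and $\Gamma_n=b^{-n}R$. The quotient $\Gamma_n/\Gamma_{n-1}\cong R/bR$ is cyclic of order $a$, and is generated by $b^{-n}$. Hence a character of $\Gamma_{n-1}$ has exactly $a$ extensions to $\Gamma_n$, and their values at $b^{-n}$ form a coset of the $a$-th roots of unity.

If $a$ is even, every character $\chi$ of $\Gamma_n$ therefore has a {\it companion}: the character that agrees with $\chi$ on $\Gamma_{n-1}$ and takes the value $-\chi(b^{-n})$ at $b^{-n}$. We write $N_n(\chi)$ for $N_n(\alpha)$ when $\chi(b^{-k})=e^{2\pi i\alpha_k}$ for $k\le n$.

\section{Riesz bases}

In this section $b$ is as in Theorem \ref{th1.1}, and $\rho$ is the largest modulus of its other conjugates. We first approximate the characters of $R$ by real frequencies of bounded size at which $\widehat\mu$ is not small.

\begin{lem}\label{th3.1}
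For every $\eta>0$ there is a constant $C$ with the following property. For each character $\chi$ of $R$ there are real numbers $u$ and $\omega_j$ such that $|u|\le C$, $|\widehat\mu(u)|\ge C^{-1}$, and
$$
\chi(b^j)=e^{2\pi i(ub^j+\omega_j)},\qquad|\omega_j|\le\eta\rho^j\qquad(j\ge0).
$$
\end{lem}

\noindent{\bf Proof.} Let $\Omega$ be the real vector space of the maps $\omega(t)=\re\sum_\sigma c_\sigma\sigma(t)$ on $R$, where $\sigma$ runs over the embeddings of $\Q(b)$ other than the identity. Give it the norm $\|\omega\|=\sup_{j\ge0}\rho^{-j}|\omega(b^j)|$, and let $U=\{\omega:\|\omega\|<\eta\}$. Every additive map $R\to\R$ has the form $t\mapsto ut+\omega(t)$. So
$$
\Theta(u,\omega)(t)=e^{2\pi i(ut+\omega(t))}
$$
defines an open homomorphism $\Theta$ of $\R\times\Omega$ onto the torus $\widehat R$. By Kronecker's theorem $\Theta(\R\times\{0\})$ is dense. Thus $\Theta(\R\times U)=\widehat R$, and by compactness $\Theta((-C_1,C_1)\times U)=\widehat R$ for some $C_1$.

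Fix $\chi$, and let $Y$ be the set of $u$ such that $\chi\in\Theta(\{u\}\times U)$. Applying the last identity to $\chi\,\Theta(-v,0)$, we see that $Y$ meets every interval $(v-C_1,v+C_1)$. Hence $Y$ has positive lower density.

The zero set of $\widehat\mu$ is the union of the progressions $Z_j=b^j(\Z+\frac12)$, $j\ge1$. We claim that each $Y\cap Z_j$ is finite. If two of its points differ by $nb^j$, then there is $\omega$ with $\|\omega\|<2\eta$ such that $nb^jt+\omega(t)\in\Z$ for all $t\in R$. Write $\operatorname{Tr}(b^jt)=b^jt+\omega^{(j)}(t)$, so that $0\ne\omega^{(j)}\in\Omega$. Then $\omega-n\omega^{(j)}$ is integer-valued on $R$. Its values at $b^k$ tend to $0$, so they vanish for large $k$, and it follows that $\omega=n\omega^{(j)}$. Hence $|n|<2\eta/\|\omega^{(j)}\|$, which proves the claim.

The upper density of $\bigcup_{j>J}Z_j$ is at most $\sum_{j>J}b^{-j}$, which tends to $0$. Therefore $Y$ contains a point at which $\widehat\mu\ne0$. We have shown that the increasing open sets
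$$
\Theta\big(\{u:\ |u|<C,\ |\widehat\mu(u)|>C^{-1}\}\times U\big),\qquad C>0,
$$
cover $\widehat R$. By compactness one of them does. \eproof

Fix $c$ with $\rho<c<\cos^2(\pi/2a)$.

\begin{lem}\label{th3.2}
For every sufficiently small $\eta>0$ there is a constant $C$ such that, given $\lambda\in\R$ and integers $k,\ell\ge1$, one can find $\lambda'\in\R$ satisfying:

\smallskip
\ {\rm (i)} for $1\le j\le k$, the number $(\lambda'-\lambda)/b^j$ is within $\eta\rho^{k+\ell-j}$ of $\Z$ if $j<k$, and of $\Z+\frac12$ if $j=k$;

\smallskip
{\rm (ii)} $|\lambda'|\le Cb^{k+\ell}$ \ and \ $\prod_{j>k}\cos^2(\pi\lambda'/b^j)\ge C^{-2}c^\ell$.
\end{lem}

\noindent{\bf Proof.} Let $\chi$ be the companion of the restriction of $e_\lambda$ to $\Gamma_k$. Extend it to $\Gamma_{k+\ell}$, one level at a time, so that $|\arg\chi(b^{-j})|\le\pi/a$ for $k<j\le k+\ell$. Apply Lemma \ref{th3.1} to the character $t\mapsto\chi(b^{-k-\ell}t)$, and put $\lambda'=b^{k+\ell}u$. Then (i) holds.

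For $k<j\le k+\ell$, the number $\lambda'/b^j$ is within $\frac1{2a}+\eta$ of $\Z$. The corresponding factors in (ii) are thus at least $c$ when $\eta$ is small. The product of the remaining factors is $|\widehat\mu(u)|^2\ge C^{-2}$. \eproof

\noindent{\bf Proof of Theorem \ref{th1.1}.} Since $\rho<c$, we can choose $p$ with $1/\log(1/\rho)<p<1/\log(1/c)$. Put $\ell_k=\lceil p\log(k+1)\rceil$ and $\beta=p\log(1/c)<1$. Then
\begin{equation}\label{eq3.1}
\sum_k\rho^{\ell_k}<\infty,\qquad c^{\ell_k}\ge c\,(k+1)^{-\beta}.
\end{equation}
Fix a small $\eta>0$. We attach a frequency $\lambda(w)$ to each finite binary word $w$. The empty word receives $0$. If $w$ has length $k-1$, we set $\lambda(w0)=\lambda(w)$, and let $\lambda(w1)$ be the number $\lambda'$ that Lemma \ref{th3.2} gives for $\lambda(w)$, $k$ and $\ell_k$. For a binary sequence $s$ put
$$
\alpha_k(s)=\lambda(s_1\cdots s_{k-1})/b^k+s_k/2 .
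$$
Let $\Sigma$ be the set of binary sequences with finitely many $1$'s. For $s\in\Sigma$, let $\lambda_s$ be the eventual value of $\lambda(s_1\cdots s_k)$, and define
$$
v_s(x)=\exp\Big(2\pi i\sum_k\alpha_k(s)x_k\Big).
$$
The series converges, since $\alpha_k(s)=\lambda_s/b^k$ for large $k$. If $s$ and $s'$ first differ at place $k$, integration in $x_k$ shows that $v_s\perp v_{s'}$. We will prove that $\{v_s\}$ is complete, and that $\{e_{\lambda_s}\}$ is a small perturbation of it.

\medskip

Let $f\in V_n$ be a unit vector. By Lemma \ref{th2.1}(i), there is a probability measure ${\mathbb P}$ on binary sequences that gives the prefix $s_1\cdots s_k$ the mass $\|N_k(\alpha(s))f\|^2$. By Lemma \ref{th2.1}(iii), ${\mathbb P}(\{s\})=|\langle f,v_s\rangle|^2$ for $s\in\Sigma$. As $\bigcup_nV_n$ is dense, completeness will follow once we show that ${\mathbb P}(\Sigma)=1$. By Lemma \ref{th2.1}(ii),
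\begin{equation}\label{eq3.2}
{\mathbb P}(s_j=0\mid s_1,\dots,s_{j-1})=\cos^2\big(\pi\lambda(s_1\cdots s_{j-1})/b^j\big),\qquad j>n.
\end{equation}

Condition on a prefix $s_1\cdots s_k$ with $k>n$ and $s_k=1$. By (\ref{eq3.2}), Lemma \ref{th3.2}(ii) and (\ref{eq3.1}), the probability that no further $1$ occurs is at least $C^{-2}c(k+1)^{-\beta}$. The events ``the last $1$ is at place $k$'' are disjoint. Hence $\sum_k(k+1)^{-\beta}{\mathbb P}(s_k=1)<\infty$, and so
\begin{equation}\label{eq3.3}
\sum_ks_k(k+1)^{-\beta}<\infty\quad\hbox{almost surely}.
\end{equation}
Under the same conditioning, the probability that there is a next $1$ and that it lies beyond place $k+\ell_k+\log k$ is at most
$$
\sum_{j>k+\ell_k+\log k}\big(\pi Cb^{k+\ell_k-j}\big)^2=O(k^{-2\log b}).
$$
This is summable in $k$, because $2\log b>1$. By the Borel--Cantelli lemma, in almost every sequence with infinitely many $1$'s, a $1$ at a large place $k$ is followed by another within $O(\log k)$ places. Since $\beta<1$, the series in (\ref{eq3.3}) diverges for such a sequence. Therefore ${\mathbb P}(\Sigma)=1$, and $\{v_s:s\in\Sigma\}$ is an orthonormal basis.

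\medskip

Summing Lemma \ref{th3.2}(i) over the places $k\ge j$ with $s_k=1$, we obtain
$$
\lambda_s/b^j\equiv\alpha_j(s)+\delta_j(s)\pmod1,\qquad|\delta_j(s)|\le\varepsilon_j:=\eta\sum_{k\ge j}\rho^{k+\ell_k-j}.
$$
By (\ref{eq3.1}), $\sum_j\varepsilon_j\le C_2\eta$, where $C_2$ does not depend on $\eta$. As $x_j\in\{0,1\}$, we have
$$
e_{\lambda_s}(x)=v_s(x)\prod_j\Big(1+(e^{2\pi i\delta_j(s)}-1)x_j\Big).
$$
For a finite nonempty set $J$ of places, let $M_J$ be multiplication by $\prod_{j\in J}x_j$. Let $H_J$ be the operator that is diagonal in the basis $\{v_s\}$, with entries $\prod_{j\in J}(e^{2\pi i\delta_j(s)}-1)$. Expanding the product shows that $L=I+\sum_JM_JH_J$ maps $v_s$ to $e_{\lambda_s}$, and
$$
\|L-I\|\le\sum_J\prod_{j\in J}2\pi\varepsilon_j\le e^{2\pi C_2\eta}-1 .
$$
For small $\eta$, the system $\{e_{\lambda_s}:s\in\Sigma\}$ is thus a Riesz basis with bounds as close to $1$ as we wish. Finally, $\mu$ is not spectral by Dai's theorem [D], since $b$ is not an even integer. \eproof

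\noindent{\bf Proof of Example \ref{ex1.2}.} The statement about powers holds because $\cos^2(\pi/2a)\ge\frac12$ for every even $a$.

Let $b>4$ be quadratic with conjugate $b'$, so that $\rho=a/b$. If $a=2$, then $\rho<\frac12$, as required. Let $a\ge4$, and suppose that $\rho\ge\cos^2(\pi/2a)$. Then $\rho>0.85$, so $b<1.2a$. Since $(1\pm b)(1\pm b')$ is a nonzero integer for both choices of the sign,
$$
1-\rho\ge\frac1{b+1}>\frac1{1.2a+1}>\frac{\pi^2}{4a^2}>\sin^2\frac\pi{2a}.
$$
This is a contradiction. \eproof

\section{A criterion for Fourier frames}

In this section $b>2$ is arbitrary. For a unit vector $v$, let $P_v$ be the projection onto $v$. Let ${\mathcal C}$ be the cone of operators $\int P_{e_\xi}\,dw(\xi)$, where $w$ is a finite positive measure on $\R$. These operators are positive and compact. Let $\K$ be the set of limits of sequences from ${\mathcal C}$ in the weak operator topology. Such sequences are bounded in norm, by the uniform boundedness principle.

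\begin{lem}\label{th4.1}
Let $T\in\K$, $M\ge1$ and $\varepsilon>0$. Then some $S\in{\mathcal C}$ is within $\varepsilon$, in norm, of a finite convex combination of the operators $E_mTE_m$, $m\ge M$. Consequently $\K$ is a convex cone that is closed under weak limits of sequences.
\end{lem}

\noindent{\bf Proof.} Let $S_m\in{\mathcal C}$ converge weakly to $T$. The operators $S_m-E_mTE_m$ are compact, uniformly bounded, and tend to $0$ in the weak operator topology. They therefore tend to $0$ weakly in the Banach space of compact operators, whose dual is the trace class. Mazur's lemma gives the first assertion.

It follows that $T$ is the weak limit of a sequence in ${\mathcal C}$ with norms at most $\|T\|+1$. The second assertion follows, since the weak operator topology is metrizable on bounded sets. \eproof

We will obtain elements of $\K$ from translations. For this we need to know how $K$ meets its translates.

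\begin{lem}\label{th4.2}
Let $t\in\R$. For $\mu$-almost every $x$ with $x+t\in K$, the points $x$ and $x+t$ differ in only finitely many digits.
\end{lem}

\noindent{\bf Proof.} Let $Y=K\cap(K-t)$, and choose $M$ with $2hb^{-M}<\Delta/b$. By martingale convergence, almost every $x\in Y$ has the following property: for all large $m$, the set $Y$ has relative measure greater than $1-2^{-M}$ in the level $m$ cylinder of $x$. Each level $m+M$ subcylinder of that cylinder then contains a point of $Y$. Choose one such point $z$ in each, with $x$ among them.

Consecutive chosen points are at distance at most $\Delta b^{-m-1}+2hb^{-m-M}<\Delta b^{-m}$. By (\ref{eq2.1}), all the points $z+t$ have the same first $m$ digits. Hence $\delta=\tau^m(z+t)-\tau^mz$ does not depend on $z$. The leftmost $z$ gives $\delta\ge-hb^{-M}$, and the rightmost gives $\delta\le hb^{-M}$. So $|\tau^m(x+t)-\tau^mx|<\Delta/b$. By (\ref{eq2.1}) again, $x$ and $x+t$ have the same digit at place $m+1$. \eproof

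Define $U_tf(x)=f(x+t)$ if $x+t\in K$, and $U_tf(x)=0$ otherwise. Changing finitely many digits preserves $\mu$, so $U_t$ is a contraction on $L^2(\mu)$ by Lemma \ref{th4.2}. A {\it positive polynomial} is a finite sum $F(\chi)=\sum_tc_t\chi(t)$, with $t\in\Q(b)$, that is nonnegative for every character $\chi$ of the additive group $\Q(b)$. We put
$$
T_F=\sum_tc_tU_t .
$$

The next lemma is stated with some extra generality, for use in Proposition \ref{th5.1}. Let $\sigma_1={\rm id},\sigma_2,\dots,\sigma_r$ be field embeddings of $\Q(b)$ into ${\mathbb C}$ with $|\sigma_j(b)|>1$; the choice $r=1$ is always allowed. Let $\iota=(\sigma_1,\dots,\sigma_r)$. For $\lambda\in{\mathbb C}^r$ and $m\ge0$ define the character
$$
\chi_{\lambda,m}(t)=\exp\big(2\pi i\re\langle\lambda,\iota(b^mt)\rangle\big).
$$
We regard it also as a function on $K$, replacing $\iota(b^mx)$ by the convergent series $\iota_m(x)=\sum_kx_k\iota(b^{m-k})$.

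Fix $\gamma\in(0,\Delta)$. Take an integrable function $\varphi\ge0$ on ${\mathbb C}^r$ such that
$$
\psi(u)=\int e^{2\pi i\re\langle\lambda,u\rangle}\varphi(\lambda)\,d\lambda
$$
is nonnegative, equals $1$ at $0$, and vanishes for $|u|\ge\gamma$. For instance, $\psi$ may be the normalized autocorrelation of a small ball.

\begin{lem}\label{th4.3}
There is $\kappa\in(0,1]$ such that, for every positive polynomial $F$, the compact positive operators
\begin{equation}\label{eq4.1}
S_m=2^m\int P_{\chi_{\lambda,m}}F(\chi_{\lambda,m})\varphi(\lambda)\,d\lambda
\end{equation}
converge weakly to $\kappa T_F$. In particular $T_F\in\K$ and $I\in\K$.
\end{lem}

\noindent{\bf Proof.} We have $S_m=\sum_tc_tS_{m,t}$, where $S_{m,t}$ has the kernel
$$
2^m\psi\big(\iota_m(x)-\iota_m(y)+\iota(b^mt)\big).
$$
This kernel lies in $[0,2^m]$, and it vanishes unless $|x+t-y|<\Delta b^{-m}$. An interval of length $2\Delta b^{-m}$ meets at most three cylinders of level $m$. So $\|S_{m,t}\|\le3$ by Schur's test, and $\|S_{m,t}f\|_\infty\le3\|f\|_\infty$.

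Let $f\in V_n$. If $x+t\notin K$, then $S_{m,t}f(x)=0$ for large $m$. Suppose that $x+t\in K$ differs from $x$ in finitely many digits. For large $m$ we then have $t=(x+t)^{(m)}-x^{(m)}$, and by (\ref{eq2.1}) only the points $y$ in the level $m$ cylinder of $x+t$ contribute. Therefore
$$
S_{m,t}f(x)=f(x+t)\,q(\tau^mx),\qquad q(z)=\int\psi\big(\iota_0(z)-\iota_0(y)\big)\,d\mu(y).
$$
By Lemma \ref{th4.2} and bounded convergence, $S_{m,t}f-(q\circ\tau^m)U_tf\to0$ in $L^2(\mu)$. Since $\tau$ is mixing, $q\circ\tau^m$ tends weakly to the constant $\kappa=\int q\,d\mu\in(0,1]$. Thus $S_{m,t}\to\kappa U_t$ weakly.

For the last statement take $r=1$. The functions $\chi_{\lambda,m}$ are then real-frequency exponentials, so $S_m\in{\mathcal C}$. \eproof

We now come to the criterion. It relies on the following theorem of Freeman and Speegle [FS]. Let $\Psi$ be a bounded measurable map from $\R$ into a separable Hilbert space, and let $w$ be a $\sigma$-finite positive measure such that $\int|\langle f,\Psi(\xi)\rangle|^2dw(\xi)$ is bounded above and below by positive multiples of $\|f\|^2$. Then $(\Psi(\xi_j))_j$ is a frame for some sequence $(\xi_j)$.

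\begin{prop}\label{th4.4}
Suppose there are constants $A,B>0$ with the following property. For all $n\ge1$ and $\varepsilon>0$ there exist $T\in\K$ and a compact self-adjoint operator $C$ such that
$$
\|T\|\le B,\qquad\|E_nTE_n\|\le\varepsilon,\qquad T\ge AI-C .
$$
Then $\mu$ is F-spectral.
\end{prop}

\noindent{\bf Proof.} We may assume that $A\le1\le B$. Replacing $C$ by the positive part of $AI-T$, which is compact, we may also assume that $0\le C\le AI$. Note that $\|TE_n\|^2\le B\|E_nTE_n\|$.

Let $\varepsilon_j=2^{-j}A/12$ and $T_0=I$. We choose integers $n_1<n_2<\cdots$, operators $T_j,C_j$ $(j\ge1)$ as in the hypothesis, and $S_j\in{\mathcal C}$ $(j\ge0)$, so that

\smallskip
(a) $\|T_jE_{n_j}\|\le\varepsilon_j$ and $\|C_j(I-E_{n_{j+1}})\|\le\varepsilon_j$ for $j\ge1$;

(b) $S_j$ is within $\varepsilon_j$ of a convex combination of the $E_mT_jE_m$ with $n_{j+2}\le m\le n_{j+3}$.

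\smallskip\noindent
To do this, start with $n_1=1$ and choose $T_1$, then $n_2$. Once $n_{j+2}$ is known, choose $T_{j+2}$ from the hypothesis and $S_j$ from Lemma \ref{th4.1}, and then take $n_{j+3}$ large enough.

Write $E'_j=E_{n_j}$ and $E'_0=0$. For $j\ge1$, condition (a) gives
$$
A(I-E'_{j+1})-2\varepsilon_jI\le T_j\le B(I-E'_j)+2\varepsilon_jI .
$$
Combining this with (b), we get
$$
A(E'_{j+2}-E'_{j+1})-3\varepsilon_jI\le S_j\le B(E'_{j+3}-E'_j)+3\varepsilon_jI .
$$
For $j=0$ we have $E'_2-\varepsilon_0I\le S_0\le E'_3+\varepsilon_0I$. Summing over $j$,
$$
\tfrac12A\,I\le\sum_{j\ge0}S_j\le\big(3B+\tfrac12A\big)I .
$$
Let $w$ be the sum of the measures that define the $S_j$. Then $\int|\langle f,e_\xi\rangle|^2dw(\xi)$ is comparable to $\|f\|^2$. Taking $f=e_{\xi_0}$ shows that $w$ is finite near each point $\xi_0$, so $w$ is $\sigma$-finite. By [FS], some sequence $(e_{\xi_j})$ is a frame. Since $\|e_\xi\|=1$, the upper frame bound limits the number of repetitions of each frequency. Deleting the repetitions leaves a Fourier frame. \eproof

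\section{Construction of Fourier frames}

We verify the criterion in two ways. The first uses companions of characters, and the second uses Riesz products. Note that an algebraic integer with a conjugate of modulus $1$ is a unit, since the inverse of that conjugate is also a conjugate.

\begin{prop}\label{th5.1}
If $b>2$ is an algebraic integer of even norm, then $\mu$ is F-spectral.
\end{prop}

\noindent{\bf Proof.} Let $\NN_n$ be the convex cone generated by the projections $N_n(\chi)$, $\chi\in\widehat{\Gamma}_n$. Each $N_n(\chi)$ acts on the factor $V_n$ alone, by the matrix $(2^{-n}\chi(x-y))_{x,y\in D_n}$. These matrices form a compact set and have trace $1$, so $\NN_n$ is closed. The existence of companions and Lemma \ref{th2.1}(i) give $I\in\NN_n\subset\NN_{n+1}$.

Let $F$ be a positive polynomial with frequencies $t\in\Gamma_n$. Such a $t$ cannot equal $\sum_{k\le m}\epsilon_kb^{-k}$ with $\epsilon_k\in\{0,\pm1\}$, $\epsilon_m\ne0$ and $m>n$, because $b^{-m}\notin\Gamma_{m-1}$. By Lemma \ref{th4.2}, $U_t$ changes no digit beyond place $n$. So for each $m\ge n$, the operator $T_F$ acts on the factor $V_m$ alone, by the matrix $(c_{y-x})_{x,y\in D_m}$. In particular,
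$$
T_F=2^n\int_{\widehat\Gamma_n}N_n(\chi)F(\chi)\,d\chi .
$$
By Fej\'er's theorem on the torus $\widehat\Gamma_n$, these operators are dense in $\NN_n$. Hence $\NN_n\subset\K$. Let ${\mathcal T}$ be the set of bounded operators that are strongly convergent sums of elements of $\bigcup_n\NN_n$. Then ${\mathcal T}\subset\K$ by Lemma \ref{th4.1}.

\medskip

We apply Lemma \ref{th4.3} with all the embeddings for which $|\sigma(b)|>1$. The remaining embeddings have $|\sigma(b)|<1$. Let $t$ be a frequency of $F$, let $m$ be large, and let $x,y\in D_m$. The number $u=b^m(x-y+t)$ lies in $R$, and for each remaining embedding
$$
|\sigma(u)|\le1+(1-|\sigma(b)|)^{-1}.
$$
If $u\ne0$, the product of all its conjugates has modulus at least $1$. Hence $|\iota(u)|\ge\gamma$ for some $\gamma\in(0,\Delta)$ that depends only on $b$. We use this $\gamma$ in the choice of $\psi$. Then $\sum_tc_t\psi(\iota(b^m(x-y+t)))=c_{y-x}$, which says that
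$$
T_F=2^m\int N_m(\chi_{\lambda,m})F(\chi_{\lambda,m})\varphi(\lambda)\,d\lambda\qquad\hbox{for large }m.
$$
For $\chi=\chi_{\lambda,m}$, let $\chi_k^*$ be the companion of $\chi|_{\Gamma_k}$. Lemma \ref{th2.1} gives $N_m(\chi)=P_\chi+\sum_{k>m}N_k(\chi^*_k)$. Integrating and comparing with (\ref{eq4.1}), we conclude that
\begin{equation}\label{eq5.1}
T_F-S_m\in{\mathcal T}\qquad\hbox{for large }m .
\end{equation}

\medskip

Now fix $n_0$, and put $\theta(T)=\operatorname{tr}(E_{n_0}TE_{n_0})$. Let $T\in{\mathcal T}$ and $\delta>0$. Choose a partial sum $N$ of the series for $T$ such that $\theta(N)$ is close to $\theta(T)$. It lies in some $\NN_n$, so we can choose $T_F$ close to $N$ in norm. For large $m$, Lemma \ref{th4.3} shows that $\theta(S_m)$ is close to $\kappa\theta(T_F)$. By (\ref{eq5.1}), the operator $T'=(T-N)+(T_F-S_m)$ lies in ${\mathcal T}$, and we can arrange that
$$
\|T'-(T-S_m)\|\le\delta,\qquad\theta(T')\le(1-\kappa)\theta(T)+\delta .
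$$
Start from $T=I$ and repeat this step finitely many times, with small values of $\delta$. We obtain an element $I-S+Z$ of $\K$ on which $\theta$ is as small as we wish, where $S\ge0$ is compact and $\|Z\|\le\frac12$. So Proposition \ref{th4.4} applies with $A=\frac12$ and $B=\frac32$. \eproof

For the rest of this section, $b>2$ satisfies one of the following conditions:

\smallskip
\ (I) $b$ is not an algebraic integer;

(II) $b$ is an algebraic integer of norm $a\ge3$, with a conjugate $\sigma(b)$ of modulus less than $1$.

\begin{lem}\label{th5.2}
There is an integer $d\ge0$, equal to $0$ in case {\rm (I)}, with the following property. Suppose that a finite sum $\sum_{k\ne0}n_kb^k$ with integer coefficients is an integer, where $|n_k|\le1$ for $k>0$ and $|n_k|\le2$ for $k<0$. Then $n_k=0$ unless $1\le k\le d$.
\end{lem}

\noindent{\bf Proof.} Let $j$ be the value of the sum, and let $p(z)=\sum n_kz^k-j$. Suppose that $p\ne0$. Then $b$ is algebraic. By Gauss's lemma, the highest and lowest coefficients of $p$ are divisible by the corresponding coefficients of the primitive minimal polynomial of $b$.

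In case (I), the highest coefficient of $p$ therefore has modulus at least $2$. So $p$ has no positive powers, and all its lower coefficients have modulus at most $2$. Since $2/(b-1)<2$, this contradicts $p(b)=0$.

In case (II), the lowest coefficient has modulus at least $3$, so $p$ has no negative powers. If $k\ge1$ is its degree, then the relations $p(b)=p(\sigma(b))=0$ give
$$
\Delta b^k\le|j|\le(1-|\sigma(b)|)^{-1}.
$$
This bounds $k$. \eproof

For $n>d$, let $Q_n$ be the operator that acts on the digits $x_{n-d},\dots,x_n$ alone, by the following matrix. For two blocks $x,y$ of these digits, the entry is $(-1)^j$ if $\sum_{l=0}^d(y_{n-l}-x_{n-l})b^l$ is an integer $j$, and is $0$ otherwise. Integrality of this sum is an equivalence relation on the blocks. The matrix is a sum of positive rank one matrices, one for each class, given by vectors with entries $\pm1$ on that class. Flipping $x_n$ preserves each class and reverses the sign of each of these vectors. Hence
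\begin{equation}\label{eq5.2}
0\le Q_n\le2^{d+1}\Pi_n,\qquad\hbox{and}\quad Q_n=2\Pi_n\ \hbox{ if }d=0 .
\end{equation}
Let $G_n=\prod_{k>n}(I-\frac23\Pi_k)$, the product converging strongly.

\begin{lem}\label{th5.3}
$Q_nG_n\in\K$ for every $n>d$.
\end{lem}

\noindent{\bf Proof.} For $M>n$ and $J\ge1$ consider the positive polynomial
$$
F(\chi)=\Big(\sum_{|j|\le J}\big(1-\tfrac{|j|}{J+1}\big)(-1)^j\chi(jb^{-n})\Big)\prod_{k=n+1}^M\big(1+\re\chi(b^{-k})\big).
$$
Its terms have frequencies $t=jb^{-n}+\sum_{k>n}\eta_kb^{-k}$, with $\eta_k\in\{0,\pm1\}$ and $\eta_k=0$ for $k>M$. Suppose that $x+t$ is obtained from $x$ by finitely many digit changes $\epsilon_k\in\{0,\pm1\}$. Then
$$
\sum_{k<n}\epsilon_kb^{n-k}+\sum_{k>n}(\epsilon_k-\eta_k)b^{n-k}=j-\epsilon_n\in\Z .
$$
By Lemma \ref{th5.2}, $\epsilon_k=\eta_k$ for $k>n$, and $\epsilon_k=0$ for $k<n-d$. Hence, by Lemma \ref{th4.2}, $U_t$ is a tensor product. It translates by $jb^{-n}$ within the block of digits $n-d,\dots,n$, and changes each later digit $x_k$ by $\eta_k$ whenever this is possible.

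The $k$-th factor of $F$ thus contributes the identity plus half the flip of $x_k$, which is $\frac32(I-\frac23\Pi_k)$. As $J\to\infty$, it follows that $T_F$ converges in norm to
$$
\big(\tfrac32\big)^{M-n}\,Q_n\prod_{k=n+1}^M\big(I-\tfrac23\Pi_k\big).
$$
Divide by the constant, let $M\to\infty$, and apply Lemmas \ref{th4.3} and \ref{th4.1}. \eproof

\begin{lem}\label{th5.4}
There are constants $L,C$ such that $\Pi_n\le C\sum_{l=0}^LQ_{n-l}$ for all $n>L+d$.
\end{lem}

\noindent{\bf Proof.} For $d=0$ this is (\ref{eq5.2}), so assume (II). Choose $L$ such that $\sum_{l>L}|\sigma(b)|^l<1$. The inequality concerns matrices acting on the digits $y_l=x_{n-l}$, $0\le l\le L+d$, and these matrices do not depend on $n$. So it suffices to show that a function $f$ of these digits that is annihilated by $Q_n,\dots,Q_{n-L}$ is annihilated by $\Pi_n$.

Suppose not. The projection $\Pi_n$ commutes with each $Q_{n-l}$, so we may assume that $f=\Pi_nf\ne0$. The group ring of $R$ is a ring of Laurent polynomials in several variables; denote its monomials by $z^t$, $t\in R$. Put
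$$
\widetilde f=\sum_yf(y)\,z^{\sum_ly_lb^l}.
$$
Since $f=\Pi_nf$, we have $\widetilde f=(1-z^1)p$, where $p\ne0$ and all exponents of $p$ have the form $\sum_{l=1}^{L+d}y_lb^l$.

The equation $Q_{n-l}f=0$ says that the alternating sum of $f$ over each class vanishes, the other digits being fixed. The exponents in such a class lie in one coset of $\Z b^l$. Hence $1+z^{b^l}$ divides $\widetilde f$. No positive power of $b$ is rational, because $|\sigma(b)|\ne b$. So the vectors $b^l\in R$ are pairwise non-parallel, and the polynomials $1-z^1$ and $1+z^{b^l}$, $0\le l\le L$, are pairwise coprime. Therefore $\prod_{l=0}^L(1+z^{b^l})$ divides $p$.

The width of the Newton polytope in the direction of the functional $t\mapsto\re\sigma(t)$ is additive under multiplication. It follows that
$$
\sum_{l=0}^L|\re\sigma(b^l)|\le\sum_{l=1}^{L+d}|\re\sigma(b^l)| .
$$
Thus $1\le\sum_{l>L}|\sigma(b)|^l$, contrary to the choice of $L$. \eproof

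\noindent{\bf Proof of Theorem \ref{th1.3}.} If $b\notin{\mathcal E}$, then either $b$ is an algebraic integer of even norm, or (I) or (II) holds. The first case is Proposition \ref{th5.1}, so we assume (I) or (II).

We have $G_k-G_{k-1}=\frac23\Pi_kG_k$, and $G_k\to I$ strongly. Hence $\sum_{k>n}\Pi_kG_k=\frac32(I-G_n)$, and
\begin{equation}\label{eq5.3}
I-E_n\le\sum_{k>n}\Pi_kG_k\le\tfrac32(I-E_n).
\end{equation}
For $n\ge d$, put $T=\sum_{k>n}Q_kG_k$. The operator $G_k$ commutes with every operator that acts on the first $k$ digits alone. So (\ref{eq5.2}) and (\ref{eq5.3}) give
$$
0\le T\le3\cdot2^d(I-E_n),
$$
and $T\in\K$ by Lemmas \ref{th5.3} and \ref{th4.1}.

For $0\le l\le L$ we have $G_k\le3^LG_{k-l}$. By Lemma \ref{th5.4}, for $k>n+L$,
$$
\Pi_kG_k\le C\sum_{l=0}^LQ_{k-l}G_k\le3^LC\sum_{l=0}^LQ_{k-l}G_{k-l}.
$$
Summing over $k$ and using (\ref{eq5.3}), we obtain
$$
I-E_{n+L}\le3^L(L+1)C\,T .
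$$
The constants do not depend on $n$, and $E_{n+L}$ has finite rank. The theorem now follows from Proposition \ref{th4.4}. \eproof

\noindent{\bf Remark.} The same proof works for any $b>2$ for which the conclusion of Lemma \ref{th5.2} holds with $d=0$. An example is $b=(3+\sqrt{37})/2$, which has norm $7$ and conjugate $b'=-1.54\ldots$ Here negative powers are excluded as in case (II), and positive powers are excluded because $\Delta b^k>k|b'|^k$ for all $k\ge1$. So ${\mathcal E}$ also contains parameters for which $\mu_b$ is F-spectral.

\section{Quadratic units}

In [PLT] and [FSW] a frame is ruled out by using a relation between two digit places. For a quadratic unit the relation involves three places, and we exploit it by summing along a long progression of places.

\medskip

\noindent{\bf Proof of Theorem \ref{th1.5}.} If $b$ is a quadratic unit, then $t=b^2+b^{-2}$ is an integer, and $b^6+b^{-6}=t^3-3t$ is even. So it suffices to prove the first statement.

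Write $b^m+b^{-m}=2q$, and suppose that $E(\Lambda)$ is a frame with bounds $A,B$. Fix $M\ge3$ and $\delta>0$. For $n\ge1$ let $k_j=n+jm$ and $r_j=(-1)^{x_{k_j}}$, $1\le j\le M$, and put
$$
f_n=\sum_{j=1}^{M-1}r_jr_{j+1},\qquad\hbox{so that}\quad\|f_n\|^2=M-1 .
$$
For $\lambda\in\Lambda$ write $\theta_j=\pi\lambda/b^{k_j}$, $c_j=\cos\theta_j$ and $s_j=\sin\theta_j$. By the independence of the digits,
$$
|\langle f_n,e_\lambda\rangle|=W\,\Big|\sum_{j=1}^{M-1}H_j\Big|,\qquad H_j=s_js_{j+1}\prod_{l\ne j,j+1}c_l ,
$$
where $W=W(\lambda)$ is the product of $|\cos(\pi\lambda/b^k)|$ over all $k\notin\{k_1,\dots,k_M\}$. The upper frame bound, applied to $\prod_j(1+r_j)$ and to $r_jr_{j+1}$, gives
\begin{equation}\label{eq6.1}
\sum_{\lambda\in\Lambda}W^2\le2^MB,\qquad\sum_{\lambda\in\Lambda}W^2H_j^2\le B .
\end{equation}

Let $\Lambda_n$ be the set of $\lambda\in\Lambda$ for which $|c_j|<\delta$ for some $j$. For such a $j$, every $H_l$ with $l\ne j-1,j$ has modulus less than $\delta$. If $1<j<M$, the relation $\theta_{j-1}+\theta_{j+1}=2q\theta_j$ also gives
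$$
|H_{j-1}+H_j|\le|\sin(\theta_{j-1}+\theta_{j+1})|=|\sin2q\theta_j|\le2q|c_j|<2q\delta .
$$
In all cases, therefore, $|\sum_lH_l|\le|H_1|+|H_{M-1}|+(M+2q)\delta$ on $\Lambda_n$. By (\ref{eq6.1}),
$$
\sum_{\lambda\in\Lambda_n}|\langle f_n,e_\lambda\rangle|^2\le6B+3(M+2q)^22^MB\delta^2 .
$$

For $\lambda\notin\Lambda_n$ we have
$$
|\langle f_n,e_\lambda\rangle|\le\delta^{-2}|\widehat\mu(\lambda)|\sum_{j=1}^{M-1}|s_js_{j+1}| .
$$
The last sum is at most $M$, and it tends to $0$ as $n\to\infty$ for each fixed $\lambda$. Since $\sum_{\lambda\in\Lambda}|\widehat\mu(\lambda)|^2\le B$, dominated convergence shows that the contribution of $\Lambda\setminus\Lambda_n$ to the frame sum tends to $0$.

Letting $n\to\infty$ and then $\delta\to0$ in the lower frame inequality for $f_n$, we get $A(M-1)\le6B$. This is false for large $M$. \eproof

We end with two questions that the above methods leave open. The first is to determine which $b>2$ in ${\mathcal E}$ give F-spectral measures. The second is to determine which F-spectral $\mu_b$ are R-spectral. In particular, we do not know whether $\mu_b$ can have an exponential Riesz basis when $b$ is not a Pisot number, or whether the bound on the conjugates in Theorem \ref{th1.1} can be removed.

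\end{document}
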